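\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\linc}{l^{\boxslash}}
\newcommand{\ldec}{l^{\boxbslash}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Line defects and longest increasing subsequences]{Line defects, partial symmetry and the distribution of the length of longest increasing subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hammersley model and its two symmetrisations are exactly solvable and give the three Tracy--Widom laws. We study the models, with no known exact solution, in which only a fraction $p<1$ of the points have mirror images and a strip about the diagonal is replaced by an arbitrary i.i.d.\ defect. Only two limit laws occur. If the defect raises the growth constant, the length is Gaussian. Otherwise it has the $\beta=2$ Tracy--Widom law, with the centring and scaling of the unperturbed model. The defect need not be weak, and critical defects are included. In particular, deleting at random any fixed proportion of the entries of a random fixed point free involution turns both the $\beta=4$ and the $\beta=1$ law into the $\beta=2$ law. The proof rests on a monotonicity formula for the directed landscape.
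\end{abstract}

\maketitle

\section{Introduction}

A limit law of random matrix theory is universal to the extent that it survives changes to the model from which it was computed. Two kinds of change are classical. One breaks a symmetry: adding a fixed multiple of a GUE matrix to a GOE matrix changes the Dyson index of the local statistics from $1$ to $2$ \cite{PM}. The other is of low rank. It leaves the law of the largest eigenvalue alone up to a critical strength, gives a new law at that strength, and gives a Gaussian beyond it \cite{BBP}. Exact formulas are available in both cases. This paper treats the corresponding two changes in the longest increasing subsequence problem, where no such formulas are known.

Let $l^\Box(z)$ be the largest number of points of a unit intensity Poisson process on an up/right path across $[0,z]^2$. This is the Hammersley model. Given that the square holds $N$ points, $l^\Box(z)$ is distributed as the length $l_N^\Box$ of the longest increasing subsequence of a uniform permutation. Making the points symmetric about the diagonal, or about the anti-diagonal, gives lengths $\linc(z)$ and $\ldec(z)$. These correspond to increasing and decreasing subsequences of fixed point free involutions. By \cite{BDJ,BR},
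\begin{equation}\label{three}
\frac{l^\Box(z)-2z}{z^{1/3}}\to F_2,\qquad \frac{\linc(z)-2z}{z^{1/3}}\to F_4,\qquad \frac{\ldec(z)-2z}{z^{1/3}}\to F_1
\end{equation}
in law, where $F_\beta$ is the Tracy--Widom distribution. The leading corrections to \eqref{three} were found by Baik and Jenkins \cite{BJ} and by Forrester and Mays \cite{FM}; for higher orders see \cite{Bo1,Bo2,YZ}. All of this work depends on exact solvability. We ask what becomes of \eqref{three} when the symmetry is only partial, or when the points near the diagonal are changed.

Give the point $(u_1,u_2)$ the coordinates $(x,t)$, with position $x=(u_1-u_2)/2$ and time $t=(u_1+u_2)/2$. Intensities always refer to $du_1du_2$. An up/right path is the graph of a $1$-Lipschitz function of time, and we write $a\le b$ if such a path leads from $a$ to $b$. For a point configuration $\omega$, let $L_\omega(a,b)$ be the largest number of points on a path from $a$ to $b$, not counting $a$. It is $-\infty$ if there is no path. Put $o_t=(0,t)$ and $l_\omega(z)=L_\omega(o_0,o_z)$.

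For $0\le p\le1$, the \emph{partially symmetrised process} $\Pi_p$ is the union of a Poisson process of intensity $p$ on $\{x>0\}$, its mirror image under $x\mapsto-x$, and an independent Poisson process of intensity $1-p$ on the plane. The cases $p=0$ and $p=1$ give $l^\Box$ and $\linc$. Next fix an integer $w\ge1$ and replace the points of $\Pi_p$ in $\{|x|<w\}$ by a \emph{defect}. This is any random configuration in that strip with the following properties.
\begin{itemize}
\item It is independent of the points outside the strip.
\item Its restrictions to the cells $\{j<t\le j+1\}$, $j\in\mathbb Z$, are i.i.d.\ up to translation.
\item The number of points in a cell has finite moments of all orders.
\end{itemize}
Call the resulting configuration $\omega$. By superadditivity the growth constant
\begin{equation}\label{kappa}
\kappa=\lim_{n\to\infty}\frac{\E\, l_\omega(n)}{n}=\sup_{n\in\mathbb N}\frac{\E\, l_\omega(n)}{n}
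\end{equation}
exists. It is finite, and $\kappa\ge2$ because a path can stay on one side of the strip.

\begin{theorem}\label{main}
Let $0\le p<1$ and let the defect be arbitrary.
\begin{enumerate}
\item[(a)] If $\kappa=2$, then
\[
\lim_{z\to\infty}\Pr\Big(\frac{l_\omega(z)-2z}{z^{1/3}}\le u\Big)=F_2(u),
\]
and the first two moments converge. This remains true if the defect varies with $z$, provided that $\kappa=2$ for each defect and $w=o(z^{1/3})$.
\item[(b)] If $\kappa>2$, then $(l_\omega(z)-\kappa z)/z^{1/2}$ converges in law to a centred Gaussian of positive variance.
\end{enumerate}
\end{theorem}

We show in \S\ref{S5} that $\kappa=2$ for $\Pi_p$ itself, and hence also when its points in the strip are removed. This has the following consequences for permutations.

\begin{cor}\label{perm}
\begin{enumerate}
\item[(i)] Fix $0<p<1$. Write a uniform fixed point free involution of $\{1,\dots,N\}$ as a list, and keep each entry independently with probability $p$. Let $l$ be the length of the longest increasing subsequence of what remains, or that of the longest decreasing one. In both cases $(l-2\sqrt{pN})/(pN)^{1/6}\to F_2$ in law.
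\item[(ii)] From a uniform permutation $\sigma$ of $\{1,\dots,N\}$ delete every entry with $|\sigma(i)-i|\le b_N$, where $b_N=o(N^{2/3})$. The length $l$ of the longest increasing subsequence of what remains satisfies $(l-2\sqrt N)/N^{1/6}\to F_2$ in law.
\end{enumerate}
\end{cor}

Earlier work concerns extra points of intensity $\alpha$ on the diagonal, at the two extreme values of $p$. For $p=1$, Baik and Rains \cite{BR} found $F_4$ for $\alpha<1$, $F_1$ for $\alpha=1$ and a Gaussian for $\alpha>1$. The case $p=0$ is the slow bond problem. There Basu, Sidoravicius and Sly \cite{BSS} proved $\kappa>2$ for every $\alpha>0$. For the lattice analogue, the diffusive fluctuations are treated in \cite{BSaS} and the size of the increase in \cite{SSZ}. Theorem \ref{main} shows that the separate critical law of Baik and Rains disappears as soon as $p<1$; see Corollary \ref{phase}. For the related class of conjugation invariant permutations, Kammoun \cite{Ka} obtained $F_2$ when there are few short cycles, and Dubach \cite{Du} obtained first order results for general cycle types.

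The substance of the theorem is part (a). An optimal path of the unperturbed model spends a time of order $z^{1/3}$ in the strip (see \cite{SSZ} for the lattice model). Emptying the strip therefore takes from that path a number of points comparable to the fluctuations. In the language of \cite{TL,HN}, a line defect is a marginal perturbation, and a new limit law is not excluded by counting exponents. Part (a) says that rerouting recovers all but $o(z^{1/3})$ of the loss.

Our proof makes use of this marginality. In \S\ref{S2} we show that $\kappa=2$ alone implies compactness of the rescaled passage times, and that each limit is a modification of the directed landscape along a line. In \S\ref{S3} we average the effect of the modification over a stationary geodesic and over translations. The average over a time $t$, divided by $t$, is dimensionless because $\frac13+\frac23=1$. It does not decrease when $t$ is doubled, and it is constant only if the modification is trivial. Its limits at small and large scales must then both be zero, so it vanishes. Part (b) is proved in \S\ref{S4}.

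Several ideas are borrowed. Gains from rerouting are accumulated over many scales in \cite{BSS}. The stationary geodesic is that of Dauvergne, Sarkar and Vir\'ag \cite{DSV}. That coalescence makes a difference of passage times locally constant goes back to \cite{BGH}. The pairing of a monotone quantity with limits at small and large scales is familiar from geometric analysis.

\section{Large $z$ form of the passage times for $\kappa=2$}\label{S2}

\subsection{Notation and known results}
In \S\ref{S2} and \S\ref{S3} the constants $C$ do not depend on the defect. We write $\|\cdot\|_q$ for the $L^q$ norm and $\br x=1+|x|$. Put $\bar L_\omega(a,b)=L_\omega(a,b)-2(t(b)-t(a))$. Then
\begin{equation}\label{super}
\bar L_\omega(a,b)\ge \bar L_\omega(a,c)+\bar L_\omega(c,b),
\end{equation}
with equality if $c$ lies on an optimal path. The rescaled passage times are
\begin{equation}\label{resc}
\cM^z_{s,t}(x,y)=z^{-1/3}\,\bar L_\omega\big((xz^{2/3},sz),(yz^{2/3},tz)\big).
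\end{equation}
We use the following results.

\smallskip\noindent
(F1) \cite{BDJ,BR} Each length $l$ in \eqref{three} satisfies $\|l(z)-2z\|_q\le C_qz^{1/3}$ for $q\ge1$ and $z\ge\frac12$. This is the convergence of moments at fixed size, averaged over the Poisson number of points.

\smallskip\noindent
(F2) \cite{DV} For a unit Poisson process, \eqref{resc} converges in law, uniformly on compact subsets of $\{s<t\}$, to the directed landscape $\cL_{s,t}(x,y)$.

\smallskip\noindent
(F3) \cite{DOV} The landscape is continuous, and $\cL_{0,1}(0,0)$ has law $F_2$. Its restrictions to time intervals with disjoint interiors are independent. Its law is invariant under translations, under reflections of space and of time, and under scaling of value, space and time by $\lambda,\lambda^2,\lambda^3$. For $r<s<t$,
\begin{equation}\label{comp}
\cL_{r,t}(x,y)=\max_v\big(\cL_{r,s}(x,v)+\cL_{s,t}(v,y)\big).
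\end{equation}
There is a random variable $Z$ with all moments finite such that
\begin{equation}\label{Lbound}
\Big|\cL_{s,t}(x,y)+\frac{(x-y)^2}{t-s}\Big|\le Z(1+|x|+|y|)^{1/4},\qquad -1\le s<t\le2,\quad x,y\in\R.
\end{equation}

\smallskip\noindent
(F4) \cite{DOV} Almost surely, for all rational $a,b$ and dyadic $s\in(0,1)$, the maximum in \eqref{comp} for $\cL_{0,1}(a,b)$ is attained at a single point $\pi_{a,b}(s)$. The geodesic $\pi_{a,b}$ extends to a continuous path from $a$ to $b$, and is nondecreasing in $a$ and $b$. Geodesics coalesce \cite{BaGH}, \cite[\S3]{DSV}: for fixed $s$, the point $\pi_{a,b}(s)$ takes finitely many values as $a,b$ range over the rationals of a bounded set.

\smallskip\noindent
(F5) \cite{MQR,NQR} If $f$ is a two-sided Brownian motion of variance $2$, independent of $\cL$, then $y\mapsto\max_x(f(x)+\cL_{s,t}(x,y))$ is again such a Brownian motion, up to a random additive constant.

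\smallskip\noindent
(F6) \cite{HP} The landscape is a black noise. By \cite{Ts} this has the following equivalent form. Let $\phi$ be a square integrable function of $\cL$ on a bounded time interval. Cut the interval into $2^k$ equal pieces, and resample $\cL$ on each piece independently with a fixed positive probability. Then the covariance of the old and new values of $\phi$ tends to $0$ as $k\to\infty$.

\smallskip
Let $\Xi,\Xi^+,\Xi^-$ be Poisson processes on the plane of intensities $p,1-p,1-p$, independent of each other and of the defect. Let $\Pi^+=\Xi\cup\Xi^+$, and let $\Pi^-$ be the mirror image of $\Xi\cup\Xi^-$. These are unit Poisson processes, and we may assume that $\omega=\Pi^\pm$ on $\{\pm x\ge w\}$. Write $\cL^{\pm,z}$ for \eqref{resc} with $\Pi^\pm$ in place of $\omega$.

Fix $p<1$. A \emph{scaling sequence} is a sequence of pairs $(\omega,z)$ such that $\kappa=2$ for each $\omega$, $w=o(z^{1/3})$, and $z\to\infty$ through integers that are eventually divisible by any given power of $2$. If $\tau>0$ is a dyadic rational, then $(\omega,\tau z)$ is eventually a scaling sequence too. In this section limits are taken along a scaling sequence, and $\cM^z_{s,t}$ is considered only for dyadic $s<t$.

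\subsection{Passage times along the strip}
Let $\Sigma=\{|x|\le w\}$. For an interval $I$ put
\[
Y_\omega(I)=\sup\{|\bar L_\omega(a,b)|:\ a\le b\text{ in }\Sigma,\ t(a),t(b)\in I\}.
\]

\begin{lemma}\label{strip}
Suppose $\kappa=2$, and let $I$ have integer endpoints and length $n\ge w^3$. Then $\Pr(Y_\omega(I)>un^{1/3})\le Cu^{-3}$ for $u>0$. The same holds for $\Pi^\pm$.
\end{lemma}

\begin{proof}
A unit Poisson process is a special case of $\omega$, so it suffices to treat $\omega$ and $I=[0,n]$. Let $H(s,t)$ be the largest number of points on a path from $(w,s)$ to $(w,t)$ inside $\{x\ge w\}$. It is superadditive and has the law of $\linc(t-s)$. Put
\[
U_n=\sup_{0\le s\le t\le n}\big(2(t-s)-H(s,t)\big).
\]
Apart from end pieces of total length at most $2$, any $[s,t]$ is a union of intervals $n2^{-k}[i,i+1]$ of length at least $\frac12$, with at most two for each $k$. So (F1) gives
\begin{equation}\label{U}
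\|U_n\|_4\le4+C\sum_{k\ge0}2^{k/4}(n2^{-k})^{1/3}\le Cn^{1/3}.
\end{equation}
The line $x=w$ can be reached from any point of $\Sigma$ in time $2w$. Hence
\begin{equation}\label{low}
\bar L_\omega(a,b)\ge-U_n-8w\qquad\text{for } a\le b\text{ in }\Sigma\text{ with times in }[0,n].
\end{equation}

Let $V_i\ge0$ be the supremum of $\bar L_\omega(a,b)$ over $a\le b$ in $\Sigma$ with times in $[in,(i+1)n]$. The $V_i$ are i.i.d. By \eqref{super} and \eqref{low}, for every $m\ge1$,
\[
\bar L_\omega(o_{-w},o_{mn+w})\ge\max_{0\le i<m}V_i-2U-16w,
\]
where $U$ has the law of $U_{mn+2w}$. Since $\kappa=2$, the left side has mean at most $0$ by \eqref{kappa}. Thus $\E\max_{i<m}V_i\le C(mn)^{1/3}$. Markov's inequality and independence now give
\[
\Pr\big(V_0>2C(mn)^{1/3}\big)\le1-2^{-1/m}\le1/m.
\]
Together with \eqref{U} and \eqref{low}, this proves the lemma.
\end{proof}

\subsection{Compactness}

\begin{prop}\label{shape}
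Let $K\ge1$, $u>0$ and $\tau=t-s\le1$. Then
\begin{align}
\limsup\ \Pr\Big(\sup_{|x|,|y|\le K}\Big|\cM^z_{s,t}(x,y)+\frac{(x-y)^2}{\tau}\Big|>u\tau^{1/6}K^{1/4}\Big)&\le Cu^{-3},\label{M1}\\
\limsup\ \Pr\big(\cM^z_{0,1}\ne\cL^{\pm,z}_{0,1}\text{ somewhere on }\pm[K,4K]^2\big)&\le CK^{-6}.\label{M2}
\end{align}
\end{prop}

\begin{proof}
Replacing $z$ by $\tau z$ and $K$ by $K\tau^{-2/3}$, we may take $[s,t]=[0,1]$. Fix $0<\eta\le\frac18$. Put
\[
\cY=z^{-1/3}(Y_\omega+Y_{\Pi^+}+Y_{\Pi^-})([-z,2z]).
\]
Let $\cE$ be the supremum of $|\cL^{\pm,z}_{r,r'}(x,y)+(x-y)^2/(r'-r)|$ over both signs, $|x|,|y|\le4K$, and $r,r'\in[-1,2]$ with $r'-r\ge\eta$. By Lemma \ref{strip}, (F2) and \eqref{Lbound},
\begin{equation}\label{YE}
\limsup\Pr(\cY>u)\le Cu^{-3},\qquad \limsup\Pr(\cE>uK^{1/4})\le Cu^{-4},
\end{equation}
with $C$ independent of $\eta$. Let $a=(xz^{2/3},0)$ and $b=(yz^{2/3},z)$, where $|x|,|y|\le4K$.

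Suppose first that $a,b$ both lie in $\{x\ge w\}$, or both in $\{x\le-w\}$. In an optimal path for one of $\omega,\Pi^\pm$, replace the part between its first and last points in $\Sigma$, if any, by an optimal path for the other. This gives
\begin{equation}\label{side}
|L_\omega(a,b)-L_{\Pi^\pm}(a,b)|\le z^{1/3}\cY.
\end{equation}
The same holds for any ordered pair in such a half-plane with times in $[-z,2z]$.

\emph{Upper bound.} If an optimal path avoids $\Sigma$, then $\cM^z_{0,1}(x,y)\le-(x-y)^2+\cE$. Otherwise let $c,c'$ be its first and last points in $\Sigma$, at times $rz\le r'z$. If $a\notin\Sigma$, the part from $a$ to $c$ sees only $\Pi^\pm$. Prolong it to the point with the same position as $c$ and time $(r+\eta)z$. By \eqref{super},
\[
z^{-1/3}\bar L_\omega(a,c)\le-\frac{x^2}{r+\eta}+\cE+\cY+o(1).
\]
This also holds if $a\in\Sigma$, since then $c=a$ and $x=o(1)$. The part from $c'$ to $b$ is treated in the same way, and the middle part contributes at most $\cY$. By the Cauchy--Schwarz inequality,
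\begin{equation}\label{touch}
\cM^z_{0,1}(x,y)\le-\frac{(|x|+|y|)^2}{1+2\eta}+2\cE+3\cY+o(1).
\end{equation}
The same bound holds for $\cL^{\pm,z}_{0,1}(x,y)$ if an optimal path for $\Pi^\pm$ meets $\Sigma$.

\emph{Lower bound.} If \eqref{side} applies, then $\cM^z_{0,1}(x,y)\ge-(x-y)^2-\cE-\cY$. If not, then $|x-y|=|x|+|y|+o(1)$. Choose $\tau_1,\tau_2\ge\eta$ with sum $1-\eta$ and with $\tau_1-\eta,\tau_2-\eta$ proportional to $|x|,|y|$. Go from $a$ to the nearest position in $\Sigma$ in time $\tau_1z$, then to the position in $\Sigma$ nearest to $b$ in time $\eta z$, and then to $b$. Using \eqref{side} for the first and last parts, when they do not start and end in $\Sigma$, we get
\[
\cM^z_{0,1}(x,y)\ge-\frac{(x-y)^2}{1-3\eta}-2\cE-3\cY-o(1).
\]
Taking $\eta$ to be a small multiple of $K^{-2}$ and using \eqref{YE} proves \eqref{M1}.

For \eqref{M2} take $\eta=\frac18$. If $L_\omega(a,b)\ne L_{\Pi^\pm}(a,b)$, then an optimal path for the larger of the two meets $\Sigma$. By \eqref{touch},
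\[
\tfrac45(x+y)^2-(x-y)^2\le3\cE+3\cY+o(1).
\]
On $\pm[K,4K]^2$ the left side is at least $\frac{44}{25}K^2$, and \eqref{YE} finishes the proof.
\end{proof}

\begin{prop}\label{tight}
Every scaling sequence has a subsequence along which $(\cL^{+,z},\cL^{-,z},\cM^z)$ converges in law to a triple $(\cL^+,\cL^-,\cM)$. Here each $\cM_{s,t}$ is continuous on $\R^2$ and the convergence to it is locally uniform. The set of all such limit laws is tight.
\end{prop}

\begin{proof}
By scaling it suffices to treat $\cM^z_{0,1}$. Local boundedness is \eqref{M1}, and we prove asymptotic equicontinuity. Write $O_P(g)$ for a quantity $X$ such that $\limsup\Pr(|X|>ug)\to0$ as $u\to\infty$, uniformly in all parameters and in the scaling sequence.

We claim that for $1\le K\le K'$ and $\tau=t-s\le1$,
\begin{equation}\label{far}
\sup_{|x|\le K,\ |y|\ge K'}\cM^z_{s,t}(x,y)\le-(K'-K)^2+O_P(K'^{1/4}),
\end{equation}
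and likewise with $x$ and $y$ interchanged. Take $y\ge K'$, the other cases being symmetric, and let $a,b$ be the unscaled endpoints. On the line at position $K'z^{2/3}$, let $c$ be the last point of an optimal path, and let $e,e'$ be the points at times $sz,tz$. After $c$ the path sees only $\Pi^+$. By \eqref{super},
\[
\bar L_\omega(a,b)\le\bar L_\omega(a,c)+\bar L_{\Pi^+}(c,b)\le\bar L_\omega(a,e')+\bar L_{\Pi^+}(e,b)+2U,
\]
where $U$ is the analogue of $U_{\tau z}$ for this line. The supremum of $L_{\Pi^+}(e,b)$ over all $b$ at time $tz$ has the law of $\frac12\ldec(2\tau z)$. So \eqref{far} follows from \eqref{M1}, (F1) and \eqref{U}.

Now let $\epsilon\le\frac12$ be dyadic and write
\[
\cM^z_{0,1}(x,y)=\max_v\big(\cM^z_{0,1-\epsilon}(x,v)+\cM^z_{1-\epsilon,1}(v,y)\big).
\]
By \eqref{M1} and \eqref{far} we can choose $K'$, independent of $\epsilon$, so that with probability as close to $1$ as we wish all maximisers for $|x|,|y|\le K$ lie in $[-K',K']$. On that event, \eqref{M1} applied to $[1-\epsilon,1]$ gives
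\[
|\cM^z_{0,1}(x,y)-\cM^z_{0,1}(x,y')|\le4K'|y-y'|/\epsilon+O_P(\epsilon^{1/6}K'^{1/4})
\]
uniformly in $|x|,|y|,|y'|\le K$. Take $\epsilon$ small, and then $|y-y'|$ small. The variable $x$ is handled in the same way. The Arzel\`a--Ascoli criterion and a diagonal argument give the subsequence. The last assertion holds because the estimates do not depend on the scaling sequence.
\end{proof}

\subsection{Independence of the two sides}
The next result is the only place in the proof of Theorem \ref{main}(a) where $p<1$ is used. It is a form of noise sensitivity; compare \cite{AHT} for geometric weights.

\begin{prop}\label{indep}
In any limit from Proposition \ref{tight}, $\cL^+$ and $\cL^-$ are independent.
\end{prop}

\begin{proof}
By Mehler's formula for Poisson processes \cite[Ch.~20]{LP}, a function of $\Pi^+$ and a function of $\Pi^-$ have correlation at most $p$. This passes to bounded continuous functions of finitely many values of $\cL^+$ and of $\cL^-$, and by density to all square integrable functions. For an interval $I$ with dyadic endpoints, let $T_I$ be the conditional expectation operator from functions of $\cL^+|_I$ to functions of $\cL^-|_I$. It therefore has norm at most $p$ on functions of mean zero.

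Cut $I$ into $2^k$ equal pieces. The restrictions of the pair $(\cL^+,\cL^-)$ to the pieces are independent, and by \eqref{comp} those of $\cL^\pm$ determine $\cL^\pm|_I$. So $T_I$ is the tensor product of the operators for the pieces. Let $\phi$ have mean zero, and let $\phi=\sum_A\phi_A$ be its Hoeffding decomposition, indexed by sets $A$ of pieces. Then
\[
\|T_I\phi\|_2^2\le\sum_Ap^{2|A|}\|\phi_A\|_2^2.
\]
The right side is the covariance in (F6) for resampling probability $1-p^2$. It tends to $0$, so $T_I\phi=0$.
\end{proof}

For $k\in\mathbb Z$ put $\cM^{(k)}_{s,t}(x,y)=2^{-k/3}\cM_{2^ks,2^kt}(2^{2k/3}x,2^{2k/3}y)$, and define $\cL^{(k)}$ in the same way. Consider a directed landscape $\cL$ and a family $\cM$ of continuous functions $\cM_{s,t}$, indexed by dyadic $s<t$. Write $D=\cM-\cL$. We call the pair $(\cL,\cM)$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $\cM_{r,t}(x,y)\ge\cM_{r,s}(x,v)+\cM_{s,t}(v,y)$ for all $r<s<t$ and $x,v,y$.
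\item[(A2)] The law of the pair is invariant under dyadic time shifts, and its restrictions to time intervals with disjoint interiors are independent.
\item[(A3)] The family $\{\cM^{(k)}\}_{k\in\mathbb Z}$ is tight. For all $k\in\mathbb Z$, $K\ge1$ and $u>0$,
\begin{align}
\Pr\Big(\sup_{|x|,|y|\le K}|D^{(k)}_{0,1}(x,y)|>uK^{1/4}\Big)&\le Cu^{-3},\label{D1}\\
\Pr\big(D^{(k)}_{0,1}\not\equiv0\text{ on }\pm[K,4K]^2\big)&\le CK^{-6}.\label{D2}
\end{align}
\end{enumerate}

\begin{prop}\label{couple}
Any limit $\cM$ from Proposition \ref{tight} can be coupled with a directed landscape $\cL$ so that $(\cL,\cM)$ is admissible.
\end{prop}

\begin{proof}
Apply Proposition \ref{tight} also to a unit Poisson process, viewed as the model with $p=0$ and a Poisson defect. By (F2) the limit is a triple $(\cL^+,\cL^-,\cL)$ of directed landscapes. By Proposition \ref{indep}, the pair $(\cL^+,\cL^-)$ has the same law in both triples. Identify these pairs, and make $\cL$ and $\cM$ conditionally independent given $(\cL^+,\cL^-)$.

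Property (A1) comes from \eqref{super}. Each of the two triples has the properties in (A2), since $sz$ is eventually an integer for each dyadic $s$. Partition the time axis at finitely many dyadic times. The restrictions of $\cL^\pm$ to the pieces determine $\cL^\pm$. Hence, given $(\cL^+,\cL^-)$, the restrictions of $\cM$ are independent, and the conditional law of each depends only on the corresponding restriction of $(\cL^+,\cL^-)$. The same is true of $\cL$, and (A2) follows.

Finally, the $k$th rescaling of either triple is the limit along the scaling sequence with $2^kz$ in place of $z$. So (A3) follows from Propositions \ref{shape} and \ref{tight}.
\end{proof}

\section{Large $z$ form of $\Pr\big(\frac{l_\omega-2z}{z^{1/3}}\le u\big)$}\label{S3}

Theorem \ref{main}(a) will follow from the next result, which concerns only the directed landscape.

\begin{prop}\label{rigid}
If $(\cL,\cM)$ is admissible, then $\cM_{0,1}=\cL_{0,1}$ almost surely.
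\end{prop}

\subsection{A stationary measure on geodesics}
Let $B$ and $\mathbf B$ be standard two-sided Brownian motions in dimensions $1$ and $3$, independent of each other and of $(\cL,\cM)$. Put $R=|\mathbf B|$ and
\[
f=B-R,\qquad g=-B-R.
\]
These are the Brownian--Bessel boundary conditions of \cite{DSV}. For $0\le s<t\le1$ and $y\in\R$, let $(a_y,b_y)$ maximise
\begin{equation}\label{obj}
f(a-y)+\cL_{s,t}(a,b)+g(b-y).
\end{equation}
A maximiser exists. Indeed, by \eqref{Lbound} and the Borel--Cantelli lemma, \eqref{obj} is at most $-R(a-y)-R(b-y)+O((1+|a|+|b|)^{1/4})$, while $R(a)/|a|^{1/3}\to\infty$ as $|a|\to\infty$. Define a measure on $\R^2$, depending only on $\cL_{s,t}$, by
\[
\rho_{s,t}(A)=\int_\R\Pr\big((a_y,b_y)\in A\mid\cL\big)\,dy.
\]
We need it only for $s,t\in\{0,\frac12,1\}$. A \emph{midpoint} of $(a,b)$ is a maximiser of $\cL_{0,1/2}(a,\cdot)+\cL_{1/2,1}(\cdot,b)$. The next lemma is implicit in the local limit theorem of \cite{DSV}, and we give a direct proof.

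\begin{lemma}\label{consist}
For these $s,t$ and each $y$, the maximiser of \eqref{obj} is almost surely unique. For $[s,t]=[0,1]$ it almost surely has a unique midpoint $c(a_y,b_y)$. For measurable $\Phi\ge0$,
\begin{equation}\label{cons}
\E\int\Phi\big(\cL_{0,1/2},a,c(a,b)\big)\,\rho_{0,1}(da,db)=\E\int\Phi(\cL_{0,1/2},a,c)\,\rho_{0,1/2}(da,dc).
\end{equation}
The corresponding identity holds for the second half $[\frac12,1]$.
\end{lemma}

\begin{proof}
Let $\hat f_0,\hat g_1$ be two-sided Brownian motions of variance $2$, independent of each other and of $\cL$. For $r\in\{0,\frac12,1\}$ define the remaining $\hat f_r,\hat g_r$, and $H_r$, by
\[
\hat f_r(v)=\max_u\big(\hat f_0(u)+\cL_{0,r}(u,v)\big),\qquad \hat g_r(v)=\max_u\big(\cL_{r,1}(v,u)+\hat g_1(u)\big),\qquad H_r=\hat f_r+\hat g_r.
\]
For $s<t$ in $\{0,\frac12,1\}$ we study the maximisers over $[-W,W]^2$ of
\begin{equation}\label{objW}
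\hat f_s(a)+\cL_{s,t}(a,b)+\hat g_t(b).
\end{equation}

\emph{The limit $W\to\infty$.} By (F5), up to additive constants, $(\hat f_s\pm\hat g_t)/2$ are independent standard Brownian motions, independent of $\cL|_{[s,t]}$. Let $X$ maximise $\hat f_s+\hat g_t$ on $[-W,W]$, and put $h_\pm=W\mp X$. Then $h_\pm\to\infty$ in probability. Given $X$, the Brownian motion $-(\hat f_s+\hat g_t)/2$ seen from $X$ consists of two independent meanders \cite{De}. By Imhof's relation \cite{Im}, the law of $(\hat f_s,\hat g_t)(X+\cdot)-(\hat f_s,\hat g_t)(X)$ on $[-h_-,h_+]$ thus has density
\[
Q=\frac\pi2\,\frac{\sqrt{h_-h_+}}{R(-h_-)R(h_+)}
\]
with respect to the law of $(f,g)$. This density is bounded in $L^2$. It tends weakly to $1$ as $h_\pm\to\infty$, because its conditional expectation given $R$ on any fixed compact set tends to $1$. Also, when $h_\pm$ are large, \eqref{obj} with $y=0$ has the same maximisers on $[-h_-,h_+]^2$ as on $\R^2$.

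Consequently, for every bounded measurable translation invariant function of $\cL|_{[s,t]}$ and the set of maximisers, the expectation for \eqref{objW} converges to that for \eqref{obj} with $y=0$.

\emph{Compatibility.} With probability tending to $1$, the following two statements hold.
\begin{itemize}
\item Each $H_r$ has a unique maximiser $X_r$ on $[-W-\sqrt W,W+\sqrt W]$, and $|X_r|\le W$.
\item For $|v|\le W$, every maximiser $u$ in $\hat g_s(v)=\max_u(\cL_{s,t}(v,u)+\hat g_t(u))$ or in $\hat f_t(v)=\max_u(\hat f_s(u)+\cL_{s,t}(u,v))$ satisfies $|u-v|\le\sqrt W$.
\end{itemize}
The first follows from (F5) and the arcsine law. The second follows from \eqref{Lbound} and the bound $O(\br u^{2/3})$ for Brownian motion.

Let $u$ be a maximiser in the formula for $\hat g_s(X_s)$. Then $H_s(X_s)\le H_t(u)\le H_t(X_t)$. The formula for $\hat f_t(X_t)$ gives $H_t(X_t)\le H_s(X_s)$ in the same way. So $u=X_t$, and \eqref{objW} takes the value $H_s(X_s)=H_t(X_t)$ at $(X_s,X_t)$. Since \eqref{objW} is at most $\min(H_s(a),H_t(b))$, this is its unique maximiser on $[-W,W]^2$. Any midpoint of $(X_0,X_1)$ is a maximiser in the formula for $\hat g_0(X_0)$ with $t=\frac12$, and so equals $X_{1/2}$.

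Letting $W\to\infty$ proves the uniqueness statements. It also shows that a translation invariant function $\Psi(\cL_{0,1/2},a,c)\ge0$ has the same expectation for two choices of $(a,c)$: the starting point and midpoint of the maximiser of \eqref{obj} for $[0,1]$, and the maximiser for $[0,\frac12]$, both with $y=0$. Take
\[
\Psi(\ell,a,c)=\int\Phi\big(\ell(\cdot-y,\cdot-y),a+y,c+y\big)\,dy.
\]
By the translation invariance of $\cL$, this gives \eqref{cons}. The second half is treated in the same way.
\end{proof}

\begin{lemma}\label{rho}
Let $I_j=[j,j+1)$. Then $\|\rho_{0,1}(I_j\times I_k)\|_3\le C\br{j-k}^{-4}$. Almost surely $\rho_{0,1}$ has full support.
\end{lemma}

\begin{proof}
By translation invariance take $j=0$. With both suprema over $a\in I_0$ and $b\in\R$, put
\begin{align*}
\zeta_y&=1+|\cL_{0,1}(y,y)|+\Big|\sup\big(\cL_{0,1}(a,b)+\tfrac12(a-b)^2\big)\Big|,\\
O_y&=\sup\Big(\sum_{v=a,b}\big(|B(v-y)-B(-y)|+|\mathbf B(v-y)-\mathbf B(-y)|\big)-\tfrac14(a-b)^2\Big).
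\end{align*}
All moments of $\zeta_y$ and $O_y$ are bounded uniformly in $y$. Suppose that $(a_y,b_y)\in I_0\times I_k$. Comparing the values of \eqref{obj} at $(a_y,b_y)$ and at $(y,y)$ gives
\[
1+2R(-y)+\tfrac14(a_y-b_y)^2\le O_y+\zeta_y.
\]
So the indicator of this event is at most $C(O_y+\zeta_y)^5(1+R(-y))^{-5/2}\br k^{-4}$. Take the expectation over $B,\mathbf B$, using H\"older's inequality with exponents $10$ and $10/9$. Since $\E R(1)^{-25/9}<\infty$, we obtain
\[
\rho_{0,1}(I_0\times I_k)\le C\br k^{-4}\int\zeta_y^5\br y^{-5/4}\,dy.
\]
Minkowski's inequality gives the first claim.

For the second, fix $a^*\ne b^*$. Choose a smooth compactly supported $\phi$ with a unique maximum at $a^*$ and a unique minimum at $b^*$. Adding $m(\phi(\cdot+y)-\phi(y))$ to $B$ adds $m(\phi(a)-\phi(b))$ to \eqref{obj}. As \eqref{obj} is continuous and bounded above, the maximisers then tend to $(a^*,b^*)$ as $m\to\infty$. By the Cameron--Martin theorem the shifted law of $B$ is equivalent to the original one. Hence, given $\cL$, the pair $(a_y,b_y)$ lies in any neighbourhood of $(a^*,b^*)$ with positive probability.
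\end{proof}

\subsection{A monotone quantity}
For an admissible pair define
\[
S(\cL,\cM)=\E\int D_{0,1}\,d\rho_{0,1},\qquad S_k=S(\cL^{(k)},\cM^{(k)}).
\]
The rescaled pairs, and their limits in law, are admissible with the same constant $C$.

\begin{lemma}\label{cont}
On admissible pairs with a common constant $C$, the functional $S$ is well defined, bounded, and continuous under convergence in law.
\end{lemma}

\begin{proof}
Let $D_{jk}$ be the supremum of $|D_{0,1}|$ on $I_j\times I_k$. By \eqref{D1}, $\|D_{jk}\|_{5/2}\le C(\br j+\br k)^{1/4}$. If $|j|\ge8$ and $|j-k|\le|j|/4$, then $\Pr(D_{jk}\ne0)\le C|j|^{-6}$ by \eqref{D2} with $K=|j|/2$. H\"older's inequality then gives $\|D_{jk}\|_{3/2}\le C|j|^{1/4-8/5}$. In the remaining cases $\br j\le C\br{j-k}$. So in all cases
\[
\|D_{jk}\|_{3/2}\le C\br j^{-5/4}\br{j-k}^2.
\]
By Lemma \ref{rho}, the expected integral of $|D_{0,1}|$ over $I_j\times I_k$ is at most $C\br j^{-5/4}\br{j-k}^{-2}$. This is summable.

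It remains to prove continuity of the contribution of one cell. The law of $\cL$ is the same for all pairs, and $\rho_{0,1}$ is a fixed measurable function of $\cL$. By Lusin's theorem, convergence in law of $(\cL,\cM)$ therefore implies joint convergence of $D_{0,1}$ and the restriction of $\rho_{0,1}$ to the cell. Hence the integrals over the cell converge in law. They are bounded in $L^{6/5}$, so their means converge.
\end{proof}

Define the gain from rerouting at the middle time by
\[
G(a,b)=\min_c\big(D_{0,1}(a,b)-D_{0,1/2}(a,c)-D_{1/2,1}(c,b)\big),
\]
where $c$ runs over the midpoints of $(a,b)$. The terms in $\cL$ cancel, so $G\ge0$ by (A1). Midpoints stay bounded when $(a,b)$ does, and limits of midpoints are midpoints. Thus $G$ is lower semicontinuous.

\begin{lemma}\label{mono}
We have $S_0-S_{-1}=\E\int G\,d\rho_{0,1}$. In particular $S_k$ is nondecreasing in $k$.
\end{lemma}

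\begin{proof}
Halving time multiplies values by $2^{-1/3}$ and positions, hence also $dy$, by $2^{-2/3}$. The law of $(f,g)$ is invariant under this Brownian scaling. Therefore
\[
\E\int D_{0,1/2}\,d\rho_{0,1/2}=2^{-1/3}\,2^{-2/3}S_{-1}=\tfrac12S_{-1},
\]
and the integral converges absolutely. By (A2), $(\cL_{0,1/2},D_{0,1/2})$ is independent of $\cL_{1/2,1}$. Both $\rho_{0,1}$ and $c(a,b)$ are functions of $\cL_{0,1/2}$ and $\cL_{1/2,1}$. So we may apply \eqref{cons} to the conditional expectations, given $\cL_{0,1/2}$, of the positive and negative parts of $D_{0,1/2}(a,c)$. This gives
\[
\E\int D_{0,1/2}(a,c(a,b))\,\rho_{0,1}(da,db)=\tfrac12S_{-1}.
\]
By stationarity the second half also contributes $\frac12S_{-1}$. This proves the identity. Applying it to $(\cL^{(k)},\cM^{(k)})$ gives $S_k\ge S_{k-1}$.
\end{proof}

\begin{lemma}\label{equal}
If $S_k$ does not depend on $k$, then $D_{0,1}\equiv0$ almost surely.
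\end{lemma}

\begin{proof}
By Lemma \ref{mono}, the open set $\{G>0\}$ has $\rho_{0,1}$-measure zero. By Lemma \ref{rho} it is empty. By scaling and stationarity, the same holds for the analogue of $G$ on every interval $[i2^{-n},(i+1)2^{-n}]$. For rational $a,b$, all successive midpoints along $\pi=\pi_{a,b}$ are unique by (F4). So for every $n$, with $t_i=i2^{-n}$,
\begin{equation}\label{add}
D_{0,1}(a,b)=\sum_{i=0}^{2^n-1}D_{t_i,t_{i+1}}\big(\pi(t_i),\pi(t_{i+1})\big).
\end{equation}

Fix rationals $a$ and $h>0$, and put $r=1-2^{-n}$. With probability tending to $1$ as $n\to\infty$, the following two statements hold.
\begin{itemize}
\item $\pi_{a,b}(r)\in[h,4h]$ for all rational $b\in[2h,3h]$.
\item $D_{r,1}\equiv0$ on $[h,4h]^2$.
\end{itemize}
The first follows from the continuity and ordering of geodesics. The second is \eqref{D2} with $K=h2^{2n/3}$.

On this event the last term of \eqref{add} vanishes for these $b$. The other terms depend on $b$ only through $\pi_{a,b}(r)$, because by uniqueness this point determines $\pi_{a,b}$ on $[0,r]$. By (F4) it takes finitely many values. Thus the continuous function $D_{0,1}(a,\cdot)$ takes finitely many values on a dense subset of $[2h,3h]$, and so is constant on that interval.

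The same holds on $[-3h,-2h]$. Varying $h$ and using continuity at $0$, we see that $D_{0,1}(a,\cdot)$ is almost surely constant on $\R$. The same argument, applied to the first term of \eqref{add}, shows that $D_{0,1}(\cdot,b)$ is constant for rational $b$. So $D_{0,1}$ is constant on $\R^2$. Letting $K\to\infty$ in \eqref{D2} shows that the constant is $0$.
\end{proof}

\subsection{Proofs of Proposition \ref{rigid} and Theorem \ref{main}(a)}
By Lemmas \ref{cont} and \ref{mono}, $S_k$ has finite limits $S_{\pm\infty}$ as $k\to\pm\infty$. By (A3) there is a sequence $k_n\to+\infty$ along which $(\cL^{(k_n)},\cM^{(k_n)})$ converges in law to an admissible pair $(\cL',\cM')$. By Lemma \ref{cont}, the sequence associated with this pair is
\[
S'_k=\lim_{n\to\infty}S_{k_n+k}=S_{+\infty}\qquad(k\in\mathbb Z).
\]
Lemma \ref{equal} gives $\cM'_{0,1}=\cL'_{0,1}$, and hence $S_{+\infty}=S'_0=0$. In the same way $S_{-\infty}=0$. By monotonicity $S_k=0$ for all $k$. Lemma \ref{equal}, now applied to $(\cL,\cM)$, proves Proposition \ref{rigid}.

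Propositions \ref{tight}, \ref{couple} and \ref{rigid} show that along every scaling sequence $\cM^z_{0,1}\to\cL_{0,1}$ in law, locally uniformly. Evaluating at $(0,0)$ gives $(l_\omega(z)-2z)/z^{1/3}\to F_2$. For general $z$, let $z^-\le z\le z^+$ be consecutive multiples of $2^{\lfloor(\log_2z)/4\rfloor}$. Then $l_\omega(z^-)\le l_\omega(z)\le l_\omega(z^+)$ and $z^+-z^-=o(z^{1/3})$, so the limit is the same. Finally, $|l_\omega(z)-2z|\le Y_\omega([0,\lceil z\rceil])$. Lemma \ref{strip} therefore gives convergence of all moments of order less than $3$. \qed

\section{Large $z$ form of $\Pr\big(\frac{l_\omega-\kappa z}{z^{1/2}}\le u\big)$}\label{S4}

Here the defect is fixed with $\kappa>2$, and constants may depend on it. The proof of Theorem \ref{main}(b) combines localisation of optimal paths, as in \cite{BSaS}, with the martingale method for stabilising functionals \cite{Pe}.

\subsection{Localisation}
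Put $h=w+2$. For integers $m,n\ge h$ define
\[
L_{m,n}=L_\omega(o_{-m},o_n),\qquad L^*_{m,n}=L_\omega(o_{-m},o_{-h})+L_\omega(o_h,o_n),\qquad \Delta=\sup_{m,n\ge h}(L_{m,n}-L^*_{m,n}).
\]

\begin{lemma}\label{Delta}
All moments of $\Delta$ are finite.
\end{lemma}

\begin{proof}
Let $h'=h+w$. On an optimal path from $o_{-m}$ to $o_n$, let $a$ be the last point in $\Sigma$ with time at most $-h'$, and $b$ the first with time at least $h'$. If there is no such point, use the corresponding endpoint. Then $a\le o_{-h}$ and $o_h\le b$, so $L_{m,n}-L^*_{m,n}\le L_\omega(a,b)$. With $r=\max(|t(a)|,t(b))$, this is at most the number of points between $o_{-r-w}$ and $o_{r+w}$. For deterministic $r$ that number has $L^q$ norm $O(r^2)$. So it suffices to show that $\sup_{m,n}r$ has all moments finite.

If $t(b)>h'$, the path makes an excursion on one side of $\Sigma$, starting before time $h'$ and ending at $b$. Round its time interval outwards to integers $i\le h'\le j$. The excursion is an optimal path which sees only $\Pi^+$ or only $\Pi^-$. Hence, for one of the signs,
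\begin{equation}\label{exc}
L_\omega(o_{i+1+w},o_{j-1-w})\le L_{\Pi^\pm}(o_{i-w},o_{j+w}).
\end{equation}
Choose $\epsilon>0$ and $n_0$ with $\E\,l_\omega(n_0)>(2+2\epsilon)n_0$. The left side of \eqref{exc} dominates a sum of $(j-i)/n_0-O(1)$ independent copies of $l_\omega(n_0)\ge0$. So it exceeds $(2+\epsilon)(j-i)$ except with exponentially small probability. By (F1), the right side exceeds this value with probability $O((j-i)^{-q})$ for every $q$. There are $d+1$ pairs $(i,j)$ with $j-i=d$, so a union bound gives the required tail for $t(b)$. The same argument applies to $t(a)$.
\end{proof}

In particular $\E\,l_\omega(m+n)\le\E\,l_\omega(m)+\E\,l_\omega(n)+\E\Delta$ for $m,n\ge h$. Together with \eqref{kappa} this gives
\begin{equation}\label{centre}
\E\,l_\omega(n)=\kappa n+O(1).
\end{equation}

\subsection{Proof of Theorem \ref{main}(b)}
Let $c^-,c,c^+$ be the points with position $w+1$ and times $0,\frac12,1$. Then $o_{-h}\le c^-$ and $c^+\le o_h$, and the square between $c^-$ and $c^+$ lies outside $\Sigma$. Let $\mathcal R_0$ be the event that $L_{m,n}=L_\omega(o_{-m},c)+L_\omega(c,o_n)$ for all $m,n\ge h$. Let $\mathcal R_j$ be its shift by time $j$.

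We claim that $\Pr(\mathcal R_0)>0$. Choose $k$ such that, with positive probability, $\Delta<k$ and the square contains no point. On this event add a uniformly random increasing chain of $k$ points between $c^-$ and $c$, and another between $c$ and $c^+$. The new passage time is at least $L^*_{m,n}+2k>L_{m,n}+k$. So every optimal path uses points of both chains, and it can be taken through $c$. Since $p<1$, the law of the enlarged configuration is absolutely continuous with respect to that of $\omega$. This proves the claim.

Let $\omega'$ be obtained from $\omega$ by resampling the slab $0<t\le1$, and put $\delta_{m,n}=L_{m,n}(\omega)-L_{m,n}(\omega')$. As $L^*_{m,n}$ is unchanged, $|\delta_{m,n}|\le\Delta(\omega)+\Delta(\omega')$. By ergodicity, the union of sufficiently many consecutive $\mathcal R_j$ has probability close to $1$. Approximating $\mathcal R_0$ by events that depend on finitely many slabs shows that
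\[
\Pr\big(\mathcal R_j(\omega)\triangle\mathcal R_j(\omega')\big)\to0\qquad(|j|\to\infty).
\]
Hence there are almost surely $i<0<j$ such that $\mathcal R_i$ and $\mathcal R_j$ hold for both configurations. Then $\delta_{m,n}$ is constant for all large $m,n$. Thus $\delta_{m,n}$ converges almost surely and in $L^2$ to a limit $\delta$.

Let $\mathcal F_j$ be generated by the points of $\omega$ with $t\le j$. Write $l_\omega(n)-\E\,l_\omega(n)=\sum_{j=0}^{n-1}\xi_{j,n}$ as a sum of martingale differences for this filtration. For $h\le j\le n-h$, the term $\xi_{j,n}$ is the shift by time $j$ of $\E[\delta_{j,n-j}\mid\mathcal F_1]$. The remaining terms are bounded in $L^2$, by Lemma \ref{Delta} with $m=h$ or $n=h$. Let $\xi_j$ be the shift by time $j$ of $\E[\delta\mid\mathcal F_1]$. The $\xi_j$ are stationary ergodic martingale differences. By orthogonality,
\[
\Big\|\sum_{j=0}^{n-1}(\xi_{j,n}-\xi_j)\Big\|_2^2=o(n).
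\]
The martingale central limit theorem \cite{Bi} and \eqref{centre} give the Gaussian limit along integers, with variance $\E\xi_0^2$. Monotonicity of $l_\omega(z)$ extends it to real $z$.

It remains to show that $\xi_0\not\equiv0$. Take $k>\E\Delta$, and let $A\in\mathcal F_1$ be the event that $\omega$ has an increasing chain of $k$ points between $c^-$ and $c^+$. It has positive probability and is independent of $\omega'$. On $A$ we have $\delta\ge k-\Delta(\omega')$. Therefore $\E[\xi_0\mathbf 1_A]\ge(k-\E\Delta)\Pr(A)>0$. \qed

\section{Partial symmetrisations and their large $N$ analogues}\label{S5}

\subsection{Increasing subsequences, and points on the diagonal}
Add to $\Pi_p$ an independent Poisson process on the diagonal with $\alpha$ points per unit time. This is a model of the type considered above. Write $l_{p,\alpha}(z)$ for its length and $\kappa(p,\alpha)$ for its growth constant.

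\begin{cor}\label{phase}
There is a nondecreasing function $\alpha_c:[0,1)\to[0,1]$ with the following property. For $0\le\alpha\le\alpha_c(p)$, including the endpoints, $(l_{p,\alpha}(z)-2z)/z^{1/3}\to F_2$ in law. For $\alpha>\alpha_c(p)$ we have $\kappa(p,\alpha)>2$, and the fluctuations are Gaussian of order $z^{1/2}$.
\end{cor}

\begin{proof}
Write $l(\omega)=l_\omega(z)$. A point $v$ off the diagonal and its mirror image $\bar v$ have the same time, so no path contains both. Hence
\[
l(\omega\cup\{v,\bar v\})=\max\big(l(\omega\cup\{v\}),l(\omega\cup\{\bar v\})\big)\le l(\omega\cup\{v\})+l(\omega\cup\{\bar v\})-l(\omega).
\]
The perturbation formula for Poisson processes \cite[Ch.~19]{LP} gives
\[
\frac{\partial}{\partial p}\E\,l_{p,\alpha}(z)=\int\E\big[l(\omega\cup\{v,\bar v\})-l(\omega\cup\{v\})-l(\omega\cup\{\bar v\})+l(\omega)\big]\,dv\le0,
\]
where $v$ runs over the half $x>0$ of the square. So $\kappa$ is nonincreasing in $p$, and $\kappa(p,0)=2$.

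By \eqref{kappa}, $\kappa$ is a supremum of continuous nondecreasing functions of $\alpha$. So $\{\alpha:\kappa(p,\alpha)=2\}$ is a closed interval $[0,\alpha_c(p)]$. We have $\alpha_c(p)\le1$ because $\kappa(1,\alpha)>2$ for $\alpha>1$ \cite{BR}. Now apply Theorem \ref{main}.
\end{proof}

\subsection{Decreasing subsequences}
\begin{prop}\label{dec}
Let $p<1$, and let $l'_p(z)$ be the largest number of points of $\Pi_p$ on a down/right path across $[0,z]^2$. Then $(l'_p(z)-2z)/z^{1/3}\to F_2$ in law.
\end{prop}

\begin{proof}
The path crosses the diagonal once. Splitting it there and rotating the two triangles shows that $(l'_p(z)-2z)/z^{1/3}$ has the law of
\[
\max_x\big(\cL^{+,z}_{0,1/2}(0,x)+\cL^{-,z}_{0,1/2}(0,-x)\big).
\]
Along a scaling sequence the maximiser is tight, by \eqref{far} for a Poisson process. By Proposition \ref{indep} the limit law is the same as for $p=0$, which is $F_2$. General $z$ follows by monotonicity as before.
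\end{proof}

\subsection{Proof of Corollary \ref{perm}}
For (i), represent the involution by $N/2$ independent uniform points of a square together with their mirror images. With probability tending to $1$, this configuration lies between two others with Poisson numbers of pairs, of means $(N\pm N^{3/5})/2$. Keep each point with probability $p$, and rescale to unit intensity. The two bounding configurations become $\Pi_p$ on squares of side
\[
z_\pm=\sqrt{p(N\pm N^{3/5})}=\sqrt{pN}+o(N^{1/6}).
\]
Apply Corollary \ref{phase} with $\alpha=0$, and Proposition \ref{dec}.

For (ii), represent $\sigma$ by $N$ uniform points of the unit square. With probability tending to $1$, every rank differs from $N$ times the corresponding coordinate by at most $N^{3/5}$. The deleted points then satisfy $|u_1-u_2|\le(b_N+2N^{3/5})/N$. Pass to a Poisson subset of mean size $z^2=N-N^{3/5}$, and rescale. This bounds $l$ below by $l_\omega(z)$, where $p=0$ and the defect is an empty strip with $w=o(z^{1/3})$. Clearly $\kappa=2$ for this defect. Since also $l\le l_N^\Box$, the claim follows from Theorem \ref{main}(a) and \cite{BDJ}. \qed

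\begin{remark}
The condition $w=o(z^{1/3})$ cannot be relaxed. Take $p=0$ and an empty strip with $w\sim cz^{1/3}$. Every chain of remaining points lies on a path from one of $(\pm w,w)$ to one of $(\pm w,z-w)$. By (F2), $(l_\omega(z)-2z)/z^{1/3}$ is then asymptotically dominated by $\cL_{0,1}(0,0)-4c$.
\end{remark}

\subsection{Finite size corrections and a conjecture}
The proof of Theorem \ref{main}(a) is by compactness, and it gives no rate. We also do not determine $\alpha_c(p)$ for $0<p<1$, nor prove that it is positive; $\alpha_c(0)=0$ is the theorem of \cite{BSS}.

As to the rate, Lemma \ref{mono} suggests the following heuristic. For a weak defect, rerouting should occur with probability of order $|S_k|$ and should then gain an amount of order $|S_k|$. This gives $S_{k+1}-S_k\asymp S_k^2$, in line with \cite{TL,HN}, and so $S_k\asymp-1/k$ for a repulsive defect. The power law corrections of the solvable cases \cite{BJ,FM} should therefore give way to logarithmic ones.

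\begin{conj}
For fixed $0<p<1$, the difference $\E\,l^\Box(z)-\E\,l_{p,0}(z)$ is of exact order $z^{1/3}/\log z$.
\end{conj}

The results above show that this difference is nonnegative and $o(z^{1/3})$.

\begin{thebibliography}{99}

\bibitem{AHT} D.~Ahlberg, M.~Hillairet and E.~Toropova, \emph{Noise sensitivity in last-passage percolation}, arXiv:2601.05361.

\bibitem{BBP} J.~Baik, G.~Ben Arous and S.~P\'ech\'e, \emph{Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices}, Ann. Probab. \textbf{33} (2005), 1643--1697.

\bibitem{BDJ} J.~Baik, P.~Deift and K.~Johansson, \emph{On the distribution of the length of the longest increasing subsequence of random permutations}, J. Amer. Math. Soc. \textbf{12} (1999), 1119--1178.

\bibitem{BJ} J.~Baik and R.~Jenkins, \emph{Limiting distribution of maximal crossing and nesting of Poissonized random matchings}, Ann. Probab. \textbf{41} (2013), 4359--4406.

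\bibitem{BR} J.~Baik and E.M.~Rains, \emph{The asymptotics of monotone subsequences of involutions}, Duke Math. J. \textbf{109} (2001), 205--281.

\bibitem{BGH} R.~Basu, S.~Ganguly and A.~Hammond, \emph{Fractal geometry of Airy$_2$ processes coupled via the Airy sheet}, Ann. Probab. \textbf{49} (2021), 485--505.

\bibitem{BSaS} R.~Basu, S.~Sarkar and A.~Sly, \emph{Invariant measures for TASEP with a slow bond}, arXiv:1704.07799.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Last passage percolation with a defect line and the solution of the slow bond problem}, arXiv:1408.3464.

\bibitem{BaGH} E.~Bates, S.~Ganguly and A.~Hammond, \emph{Hausdorff dimensions for shared endpoints of disjoint geodesics in the directed landscape}, Electron. J. Probab. \textbf{27} (2022).

\bibitem{Bi} P.~Billingsley, \emph{The Lindeberg--L\'evy theorem for martingales}, Proc. Amer. Math. Soc. \textbf{12} (1961), 788--792.

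\bibitem{Bo1} F.~Bornemann, \emph{Asymptotic expansions relating to the distribution of the length of longest increasing subsequences}, arXiv:2301.02022.

\bibitem{Bo2} F.~Bornemann, \emph{Asymptotic expansions relating to the lengths of longest monotone subsequences of involutions}, arXiv:2306.03798.

\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022), 201--285.

\bibitem{DSV} D.~Dauvergne, S.~Sarkar and B.~Vir\'ag, \emph{Three-halves variation of geodesics in the directed landscape}, Ann. Probab. \textbf{50} (2022), 1947--1985.

\bibitem{DV} D.~Dauvergne and B.~Vir\'ag, \emph{The scaling limit of the longest increasing subsequence}, arXiv:2104.08223.

\bibitem{De} I.V.~Denisov, \emph{A random walk and a Wiener process near a maximum}, Theory Probab. Appl. \textbf{28} (1984), 821--824.

\bibitem{Du} V.~Dubach, \emph{A geometric approach to conjugation-invariant random permutations}, arXiv:2402.10116.

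\bibitem{FM} P.J.~Forrester and A.~Mays, \emph{Finite size corrections relating to distributions of the length of longest increasing subsequences}, arXiv:2205.05257.

\bibitem{HP} Z.~Himwich and S.~Parekh, \emph{The directed landscape is a black noise}, arXiv:2404.16801.

\bibitem{HN} T.~Hwa and T.~Nattermann, \emph{Disorder-induced depinning transition}, Phys. Rev. B \textbf{51} (1995), 455--469.

\bibitem{Im} J.-P.~Imhof, \emph{Density factorizations for Brownian motion, meander and the three-dimensional Bessel process, and applications}, J. Appl. Probab. \textbf{21} (1984), 500--510.

\bibitem{Ka} M.S.~Kammoun, \emph{Universality for random permutations and some other groups}, arXiv:2012.05845.

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press (2018).

\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik, \emph{The KPZ fixed point}, Acta Math. \textbf{227} (2021), 115--203.

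\bibitem{NQR} M.~Nica, J.~Quastel and D.~Remenik, \emph{One-sided reflected Brownian motions and the KPZ fixed point}, Forum Math. Sigma \textbf{8} (2020), e63.

\bibitem{PM} A.~Pandey and M.L.~Mehta, \emph{Gaussian ensembles of random Hermitian matrices intermediate between orthogonal and unitary ones}, Commun. Math. Phys. \textbf{87} (1983), 449--468.

\bibitem{Pe} M.D.~Penrose, \emph{A central limit theorem with applications to percolation, epidemics and Boolean models}, Ann. Probab. \textbf{29} (2001), 1515--1546.

\bibitem{SSZ} S.~Sarkar, A.~Sly and L.~Zhang, \emph{Infinite order phase transition in the slow bond TASEP}, arXiv:2109.04563.

\bibitem{TL} L.-H.~Tang and I.F.~Lyuksyutov, \emph{Directed polymer localization in a disordered medium}, Phys. Rev. Lett. \textbf{71} (1993), 2745--2748.

\bibitem{Ts} B.~Tsirelson, \emph{Nonclassical stochastic flows and continuous products}, Probab. Surveys \textbf{1} (2004), 173--298.

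\bibitem{YZ} L.~Yao and L.~Zhang, \emph{Asymptotic expansion of the hard-to-soft edge transition}, arXiv:2309.06733.

\end{thebibliography}
\end{document}
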